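\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\pp}{\mathbf{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\bw}{{\textstyle\bigwedge}}

\title{The first syzygy of each weight in embeddings of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth complex projective variety in a sufficiently positive embedding, we determine to leading order where each row of weight $2\leq q\leq \dim X$ of the Betti table begins. The leading coefficient is given by the least degree of a $(q-1)$-dimensional subscheme with non-zero top cohomology.
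\end{abstract}

\maketitle

The Koszul cohomology group $K_{p,q}(X,B;L)$ of a line bundle $B$ on a variety $X$ embedded by $L$ is the space of $p$th syzygies of weight $q$ of the module $\bigoplus_m H^0(X,B\otimes L^{m})$. For fixed $q$, these groups form the $q$th row of the Betti table. Let $X$ be a smooth complex projective variety of dimension $n\geq 2$ and set $L_d:=A^{d}\otimes P$, where $A$ is ample and $P$ is arbitrary. The $q$th row begins at the index
$$c_q(d):=\min\bigl\{p: K_{p,q}(X,B;L_d)\neq 0\bigr\}.$$
For $B=\O_X$, the number $c_2(d)$ records where property $N_p$ first fails. It has been bounded from below by Green \cite{G1}, Ein and Lazarsfeld \cite{EL1}, Pareschi \cite{Pa}, Bangere and Lacini \cite{BL} and many others, and from above in \cite{OP} and \cite{EGHP}.

The study of all rows at once was begun by Ein and Lazarsfeld \cite{EL2}. They proved that $c_q(d)\leq C d^{q-1}$ for $2\leq q\leq n$ and conjectured a lower bound of the same order. Park \cite{P} proved this conjecture, using a reduction due to Raicu \cite{R}. The constants in the two bounds depend on auxiliary embeddings and are far apart. This leaves the problem of finding the true coefficient of $d^{q-1}$, if there is one, and of saying what it measures. For $1\leq s\leq n-1$ we define
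$$\delta_s(X,B):=\min\Bigl\{\deg T:\ T\subset X \text{ a subscheme of dimension } s,\ \ H^s(T,B_{|T})\neq 0\Bigr\},$$
where $\deg T:=A^s\cdot[T]$. Complete intersections of large degree show that this is finite. Our main result solves the problem.

\begin{theorem}\label{main}
For every $2\leq q\leq n$ one has
$$\lim_{d\to\infty}\frac{c_q(d)}{d^{q-1}}=\frac{\delta_{q-1}(X,B)}{(q-1)!}.$$
\end{theorem}

To our knowledge, even the existence of the limit had not been established outside special cases. If $H^i(X,B)=0$ for $0<i<n$, then $K_{p,q}(X,B;L_d)$ is dual to $K_{r_d-n-p,\,n+1-q}(X,\omega_X\otimes B^{\vee};L_d)$, where $r_d=h^0(L_d)-1$ and $d\gg0$, see \cite[Proposition 3.5]{EL2}. In this case Theorem \ref{main} also locates the other end of the rows $1\leq q\leq n-1$, at
$$p=r_d-\bigl(\delta_{n-q}(X,\omega_X\otimes B^{\vee})+o(1)\bigr)\frac{d^{n-q}}{(n-q)!}.$$

For $X=\pp^n$ and $B=\O(b)$ with $b\geq 0$, it is conjectured in \cite{EL2} that $c_q(d)=\binom{d+q}{q}-\binom{d-b-1}{q}-q$ when $d$ is large. The leading term of this expression turns out to be a lower bound on every variety.

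\begin{theorem}\label{universal}
If $A$ is very ample and $B=A^{b}$ with $b\geq 0$, then for $2\leq q\leq n$
$$\lim_{d\to\infty}\frac{c_q(d)}{d^{q-1}}\geq\frac{b+q+1}{(q-1)!},$$
with equality whenever $X$ contains a linear space of dimension $q$.
\end{theorem}

For comparison, the coefficient obtained in \cite[Theorem 1.2]{P} for $\pp^n$ is $1/n!$.

The proof of Theorem \ref{main} is a double induction on $q$ and $d$, carried out by cutting with a general hypersurface of large degree. It depends on the following Lefschetz property of the invariant $\delta_s$.

\begin{theorem}\label{lefschetz}
Let $A$ be very ample and $2\leq s\leq n-1$. If $k\gg0$ and $Y\in|A^k|$ is general, then
$$\delta_{s-1}\bigl(Y,B(Y)_{|Y}\bigr)=k\cdot\delta_s(X,B).$$
\end{theorem}

To such a hypersurface one attaches the \emph{Lazarsfeld--Mukai bundle} $F$, defined as in \cite{La1} by the elementary transformation
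$$0\longrightarrow F\longrightarrow H^0(Y,L_d)\otimes\O_X\longrightarrow L_{d|Y}\longrightarrow 0.$$
It is the quotient of the kernel bundle of $L_d$ by that of $L_{d-k}$. The resulting filtration shows, roughly, that $c_q(d)$ exceeds $c_q(d-k)$ by the corresponding number in weight $q-1$ on $Y$. Inductions on the degree by projection of syzygies have been used for the linear strand by Aprodu \cite{A} and Kemeny \cite{K}. In higher weight there are error terms, which live on $Y$ and involve exterior powers of order $d^{q-1}$. We dispose of them by showing that $Y$ has large Seshadri constants at \emph{every} point, and by proving a version of Park's theorem whose constant grows with the Seshadri constants. The induction ends in weight one, where we use Green's Linear Syzygy Theorem \cite{G2}.

Finally we record the case of abelian varieties. Here the Betti table sees the subvarieties of least degree in every dimension.

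\begin{theorem}\label{abelian}
If $X$ is an abelian variety and $B=\O_X$, then $(q-1)!\,c_q(d)/d^{q-1}$ tends to the least degree of a subvariety of dimension $q-1$, for $2\leq q\leq n$. In particular, if $A=\O_X(\Theta)$ is a principal polarization whose class $\theta$ generates the ring of rational Hodge classes, then
$$c_q(d)\sim m_q\binom{n}{q-1}d^{q-1},$$
where $m_q$ is the least positive integer such that $m_q\,\theta^{n-q+1}/(n-q+1)!$ is effective.
\end{theorem}

For a very general Jacobian, for instance, $m_q=1$ for all $q$.

\section{Koszul cohomology and subschemes}

Replacing $A$ by a power and separating the values of $d$ into residue classes does not affect Theorem \ref{main}. We therefore assume that $A$ embeds $X$ in $\pp^N$, and we write $\mathcal F(k):=\mathcal F\otimes A^k$. Throughout, $s:=q-1$, so that $1\leq s\leq n-1$.

For a globally generated line bundle $L$ with $V:=H^0(L)$, let $M_L$ be the kernel of $V\otimes\O\to L$ and set
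$$Q_j(L):=\bigl(\bw^jV\otimes\O\bigr)/\bw^jM_L\cong\bw^{j-1}M_L\otimes L .$$
Thus $Q_0(L)=0$. For a coherent sheaf $\mathcal B$, for $q\geq2$ and $d\gg0$, one has by \cite[Proposition 2.1]{P}
\begin{equation}\label{koszul}
K_{p,q}(X,\mathcal B;L_d)=H^{q-1}\bigl(X,Q_{p+q}(L_d)\otimes\mathcal B\bigr).
\end{equation}
Park's theorem \cite[Theorem 1.1]{P} states that for $q\leq n+1$ there is $C>0$, depending on $\mathcal B$, such that this group vanishes for $p\leq Cd^{q-1}$ and $d\gg0$. Combined with the secant construction of \cite{EGHP} and \cite{EL2}, it gives the easier half of Theorem \ref{main}.

\begin{prop}\label{nonvan}
Let $T\subset X$ be a subscheme of dimension $s$ with $H^s(T,B)\neq0$. Then $c_q(d)\leq h^0(T,L_d)-q$ for $d\gg0$.
\end{prop}

\begin{proof}
Put $L=L_d$ and $j=h^0(T,L)=\deg T\cdot d^s/s!+O(d^{s-1})$. As $H^0(X,L)\to H^0(T,L)$ is onto, $Q_j(L)_{|T}$ surjects onto $Q_j(L_{|T})\cong\O_T$. Since $\dim T=s$, we get $H^s(T,Q_j(L)\otimes B)\neq0$. Moreover
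$$H^{s+1}\bigl(X,Q_j(L)\otimes\I_T\otimes B\bigr)=K_{j-q-1,\,q+1}(X,\I_T\otimes B;L)$$
vanishes by Park's theorem, because $j=o(d^{q})$. Hence $H^s(X,Q_j(L)\otimes B)\neq0$.
\end{proof}

We recall some duality. For a subscheme $T\subset X$ of dimension $r$, let $\omega_T:=\mathcal Ext^{n-r}(\O_T,\omega_X)$. Then $H^r(T,B)^{\vee}=H^0(\omega_T\otimes B^{\vee})$, and all associated points of $\omega_T$ have dimension $r$. If $T'\subset T$ also has dimension $r$, then $\omega_{T'}\subset\omega_T$ is the subsheaf killed by $\I_{T'}$. For a non-zero section $\theta$ of $\omega_T\otimes B^{\vee}$, we denote by $\Supp(\theta)$ the \emph{scheme} defined by its annihilator. It has pure dimension $r$, and $H^r(\Supp(\theta),B)\neq0$.

If $\gamma=\sum m_iZ_i$ is an effective $r$-cycle on a smooth variety $Y$, we let $Y\langle\gamma\rangle\subset Y$ be the subscheme defined by the intersection of the symbolic powers $\I_{Z_i/Y}^{(m_i)}$. It contains every subscheme without embedded components whose cycle is $\gamma$.

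\subsection{Syzygies of weight one}
The following lemma starts our induction. The reduction to a sheaf on a power of $Y$ is the one of Ein, Lazarsfeld and Yang \cite{ELY}. We also need the Linear Syzygy Theorem \cite{G2}, \cite[Theorem 7.1]{E}. It says that if $R=\bigoplus_{i\geq0}R_i$ is a finitely generated graded module over $\Sym V$ and the Koszul map $\bw^pV\otimes R_0\to\bw^{p-1}V\otimes R_1$ is not injective, then $p$ is at most the larger of $\dim R_0-1$ and the dimension of the cone $\{v\otimes\lambda\in V\otimes R_0: v\lambda=0\}$. In particular
\begin{equation}\label{lst}
p\leq\dim R_0-1+\max_{0\neq\lambda\in R_0}\dim\{v\in V: v\lambda=0\}.
\end{equation}

\begin{lemma}\label{weightone}
Let $Y\subset X$ be smooth, $G$ a line bundle on $Y$, $U\subset H^0(Y,G)$ a subspace and $a\geq1$. For an effective $0$-cycle $\gamma$ on $Y$, let $\Lambda_\gamma\subset H^0(Y\langle\gamma\rangle,G)^{\vee}$ be the annihilator of $U$. Assume that
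$$\operatorname{length}\Supp(\lambda)\geq a+\dim\Lambda_\gamma$$
whenever $\deg\gamma=a$ and $0\neq\lambda\in\Lambda_\gamma$. Then for $d\gg0$ the map
$$\bw^aH^0(Y,L_d)\otimes U\longrightarrow H^0\bigl(Y,Q_a(L_{d|Y})\otimes G\bigr)$$
is surjective.
\end{lemma}

\begin{proof}
On $Y\times Y^a$, with coordinates $(y;x_1,\ldots,x_a)$, let $\mathcal Z$ be defined by the product of the ideals of the diagonals $\{y=x_i\}$. It is finite over $Y^a$. Let $\mathcal C$ be the cokernel of $U\otimes\O_{Y^a}\to\mathrm{pr}_{2*}(\O_{\mathcal Z}\otimes G)$.

The diagonal of $Y\times Y$ and its ideal are flat over the first factor. So for $L=L_{d|Y}$ and $d\gg0$, the K\"unneth formula gives $R\mathrm{pr}_{1*}(\I_{\mathcal Z}\otimes L^{\boxtimes a})=M_L^{\otimes a}$. Hence $H^0(Q_a(L)\otimes G)$ is the alternating part of $H^0(\mathcal Z,G\boxtimes L^{\boxtimes a})$. By Serre vanishing, the cokernel of our map embeds in the alternating part of $H^0(\mathcal C\otimes L^{\boxtimes a})$. Since $L^{\boxtimes a}$ descends along $\pi:Y^a\to\Sym^aY$, it suffices to show that the alternating part of $\pi_*\mathcal C$ is zero.

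Suppose that its fibre at $\gamma=\sum m_xx$ is non-zero. Let $\Xi:=\pi^{-1}(\gamma)$, as a scheme, and $\Gamma:=Y\langle\gamma\rangle$. We claim that $\mathcal Z\cap(Y\times\Xi)\subset\Gamma\times\Xi$. Work at a point where $y=x$, and let $I$ be the set of the $m_x$ indices with $x_i=x$. For $f\in\m_x$, the product $\prod_{i\in I}(f(y)-f(x_i))$ vanishes on $\mathcal Z$, and the elementary symmetric functions of the $f(x_i)$ with $i\in I$ vanish on $\Xi$. So $f(y)^{m_x}$ vanishes on the intersection. These powers generate $\m_x^{m_x}$, which proves the claim.

Choose $L$ so positive that $V=H^0(Y,L)$ surjects onto $H^0(\Gamma,L)$ and $V^{\otimes a}$ surjects onto $H^0(\Xi,L^{\boxtimes a})$. By the claim, a non-zero functional on the fibre gives a non-zero element $\varphi\in\bw^aV^{\vee}\otimes\Lambda_\gamma$. For $v_0,\ldots,v_a\in V$, the determinant of the values of the $v_l$ at $y,x_1,\ldots,x_a$ lies in $\I_{\mathcal Z}$, as one sees by subtracting the first column from the others. Therefore
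$$\sum_l(-1)^l\varphi\bigl(v_0\wedge\ldots\wedge\widehat{v_l}\wedge\ldots\wedge v_a\otimes gv_l\bigr)=0\quad\text{for all } g\in H^0(\Gamma,G\otimes L^{\vee}).$$
Let $R$ be the $\Sym V$-submodule of $\bigoplus_{i\geq0}H^0(\Gamma,G\otimes L^{-i})^{\vee}$ generated by $R_0=\Lambda_\gamma$. Identify $\bw^aV^{\vee}$ with $\bw^pV$, where $p=\dim V-a$. The last equation says that $\varphi$ is killed by the Koszul map. The annihilator of $\lambda$ in $V$ has codimension $\operatorname{length}\Supp(\lambda)$. Thus \eqref{lst} yields $\lambda\neq0$ with $\operatorname{length}\Supp(\lambda)\leq a+\dim\Lambda_\gamma-1$, a contradiction.
\end{proof}

\section{Kernel bundles and Seshadri constants}

The next result combines the exact sequence on which \cite{P} is based with vanishing on blow-ups of diagonals, in the manner of \cite{BEL} and \cite{LPP}. What matters for us is the factor $b/\varepsilon$.

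\begin{prop}\label{crude}
Let $Y$ be a smooth projective variety of dimension $m\geq 1$, $H$ a very ample divisor and $0<\varepsilon\leq1$. Assume $\mult_xC\leq\varepsilon\,(H\cdot C)$ for all integral curves $C\subset Y$ and all points $x$. Then there is a constant $c$ with the following property. Let $i,e\geq1$ be integers and $b\geq0$. Let $G,L_1,\ldots,L_j$ be line bundles such that $G-(b+c)H$ and all $L_u-(e+c)H$ are nef. If
$$j\leq\frac{b}{2m\varepsilon}\Bigl(\frac{e}{2m}\Bigr)^{i-1},$$
then $H^i(Y,M_{L_1}\otimes\cdots\otimes M_{L_j}\otimes G)=0$.
\end{prop}

\begin{proof}
Take a finite map $Y\to\pp^m=\Sym^m\pp^1$ given by sections of $H$, and put $\widetilde Y:=Y\times_{\pp^m}(\pp^1)^m$. After composing with a general automorphism of $\pp^m$, it is smooth by Kleiman's theorem. It is finite and flat over $Y$, so we may prove the vanishing on $\widetilde Y$. We omit pull-backs from the notation. On $\widetilde Y$ we have $H=h_1+\cdots+h_m$, where $h_l$ is the class of a fibre over the $l$th factor.

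Let $\mathrm{Bl}$ be the blow-up of the diagonal of $Y\times Y$, with exceptional divisor $E$ and projections $\rho,\rho'$ to $Y$. Both projections are smooth. By hypothesis $2\varepsilon\rho^*H-E$ is ample on the fibres of $\rho'$. So $2\varepsilon\rho^*H+c_1\rho'^*H-E$ is ample for some $c_1$. We fix $c\geq m$ so large that $cH-K_{\widetilde Y}$ and $(c-mc_1)H-K_Y$ are ample, and that every line bundle $D$ on $Y$ with $D-cH$ nef is globally generated and has no higher cohomology. Call such $D$ \emph{admissible}.

\vskip 3pt
\noindent\emph{Step 1. Let $D_1,\ldots,D_a$ be admissible, $S\subset\{1,\ldots,m\}$, and $G'$ a line bundle on $\widetilde Y$. Assume that $G'-(c+2m\varepsilon a)H+\sum_{l\in S}w_lh_l$ is nef for some integers $w_l\geq0$. Then $H^i(\widetilde Y,M_{D_1}\otimes\cdots\otimes M_{D_a}\otimes G')=0$ for $i>|S|$.}

Put $G'':=G'+\sum w_lh_l$ and represent $w_lh_l$ by a union of general fibres. Our bundle then has a right resolution of length $|S|$. Its terms are sums of restrictions of $\bigotimes M_{D_u}\otimes G''$ to smooth fibres $\Phi$ of the maps $\widetilde Y\to(\pp^1)^{S'}$, with $S'\subset S$. It suffices to show that these restrictions have no higher cohomology.

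Let $\Phi'$ be the fibre product over $Y$ of $\Phi$ and $a$ copies of $\rho:\mathrm{Bl}\to Y$. It is smooth. Since $R\rho_*(\rho'^*D(-E))=M_D$, the cohomology in question is that of $G''+\sum_u(\rho_u'^*D_u-E_u)$ on $\Phi'$. As $K_\Phi=K_{\widetilde Y|\Phi}$, subtracting $K_{\Phi'}$ leaves
$$\bigl(G''-K_{\widetilde Y}-2m\varepsilon aH\bigr)+\sum_u\Bigl(m\bigl(2\varepsilon H+c_1\rho_u'^*H-E_u\bigr)+\rho_u'^*\bigl(D_u-K_Y-mc_1H\bigr)\Bigr).$$
This class is ample, and Kodaira vanishing applies.

\vskip 3pt
\noindent\emph{Step 2. Two filtrations.} For $0\leq l\leq m$, regard $U_l:=\Sym^{m-l}H^0(\pp^1,\O(e))$ as the space of symmetric sections of $\O(e(h_{l+1}+\cdots+h_m))$. As observed in \cite{P}, evaluation in the $l$th variable is a surjection $U_{l-1}\otimes\O\to U_l\otimes\O(eh_l)$. Its kernel is $\Sym^{m-l+1}M_{\O_{\pp^1}(e)}$, a sum of copies of $\O(-(m-l+1)h_l)$. For admissible $D$ we set
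$$K_l(D):=\ker\Bigl\{H^0(Y,D)\otimes U_l\otimes\O_{\widetilde Y}\to D\bigl(e(h_{l+1}+\cdots+h_m)\bigr)\Bigr\}.$$
Then $K_m(D)=M_D$, and there are exact sequences
\begin{gather}
0\longrightarrow\bigoplus\O\bigl(-(m-l+1)h_l\bigr)\longrightarrow K_{l-1}(D)\longrightarrow K_l(D)(eh_l)\longrightarrow0,\label{first}\\
0\longrightarrow M_D\otimes U_l\longrightarrow K_l(D)\longrightarrow D\otimes R_l\longrightarrow0.\label{second}
\end{gather}
Here $R_l$ is the kernel of the evaluation map of $U_l$. It is filtered by line bundles $\O(\sum n_th_t)$ with all $n_t\geq-m$. So $D\otimes R_l$ is filtered by nef line bundles.

\vskip 3pt
\noindent\emph{Step 3.} Put $D_u:=L_u-eH$. Since $U_0=H^0(\pp^m,\O(e))$, the space $H^0(D_u)\otimes U_0$ maps onto a base point free subspace of $H^0(Y,L_u)$. The kernel bundle of this subspace is a summand of $K_0(D_u)$, and it is a subbundle of $M_{L_u}$ with trivial quotient. It is thus enough to prove the vanishing for $G$ tensored with a product of $a_0\leq j$ bundles $K_0(D_u)$.

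We apply \eqref{first} to every factor, for $l=1,2,\ldots$ in turn. After $l$ steps the graded pieces are products of $a_l$ bundles $K_l(D_u)$, twisted by $G+n_1h_1+\cdots+n_lh_l$, where $a_0\geq a_1\geq\cdots\geq a_l$ and
$$n_t=ea_t-(m-t+1)(a_{t-1}-a_t).$$
Let $S$ be the set of $t\leq l$ with $n_t<2ma_t$. For $t\in S$ we have $a_t<\frac{2m}{e}a_{t-1}$. We stop refining a piece as soon as $|S|=i-1$ or $l=m$.

If $|S|=i-1$, then $a_l\leq j(2m/e)^{i-1}\leq b/(2m\varepsilon)$. We filter the piece by \eqref{second}. As $n_t\geq0$ for $t\notin S$, Step 1 applies to each resulting term. Otherwise $l=m$ and $|S|<i$. The factors are then the bundles $M_{D_u}$, and $n_t\geq2m\varepsilon a_m$ for all $t\notin S$. So Step 1 applies again.
\end{proof}

\section{Cycles of low degree on general hypersurfaces}

In this section $Y=\{t=0\}\subset X$ is cut out by a general form $t$ of degree $k\gg0$. All constants are independent of $k$ and $Y$. The lower bound on $k$ and the generality of $t$ depend on these constants.

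\begin{lemma}\label{contact}
For every $D$ there is $\mu=\mu(D)$ such that $(Y\cdot C)_x\leq\mu$ for every integral curve $C\subset X$ of degree at most $D$ and every $x\in C$. In particular $Y$ contains no positive-dimensional subvariety of degree at most $D$.
\end{lemma}

\begin{proof}
These curves form a bounded family, of dimension $f$ say. For $k\gg0$ the forms of degree $k$ cut out on each $C$ a vector space of dimension $k\deg C+1-p_a(C)\geq k\deg C+1-D^2$. A non-zero element with a local intersection number greater than $\mu$ vanishes at no more than $k\deg C-\mu$ points of $C$. These points determine it up to a scalar and finitely many choices. So for $k\geq\mu$ the forms that are bad for $C$, including those that vanish on $C$, have codimension at least $\mu-D^2$. Take $\mu>D^2+f$.
\end{proof}

Let $\mathfrak b$ be an ideal sheaf with finite cosupport. For an integral curve $C$, let $(\mathfrak b\cdot C)$ be the colength of the ideal generated by $\mathfrak b$ on the normalization of $C$. We put
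$$\sigma(\mathfrak b):=\sup_C\frac{(\mathfrak b\cdot C)}{\deg C}.$$
This is the $s$-invariant of \cite{CEL}. Clearly $\sigma(\mathfrak b\mathfrak b')\leq\sigma(\mathfrak b)+\sigma(\mathfrak b')$, and $\sigma(\mathfrak b)\leq e$ if $\mathfrak b(e)$ is globally generated.

\begin{lemma}\label{seshadri}
For every $\varepsilon>0$ there is an integer $w\geq1$ such that the ideal $\mathfrak a_x:=\I_Y+\m_x^w$ satisfies $\sigma(\mathfrak a_x)\leq\varepsilon w$ for all $x\in Y$. In particular $\mult_xC\leq\varepsilon\deg C$ for all integral curves $C\subset Y$.
\end{lemma}

\begin{proof}
Set $D_n:=\deg X$. Given $D_r$ with $r\geq2$, choose $e_r$ so large that, with $a_r:=\lceil e_r/\varepsilon\rceil$,
\begin{equation}\label{count}
\binom{e_r+r}{r}>D_r\,\mu(D_r)\binom{a_r+r-2}{r-1},
\end{equation}
and set $D_{r-1}:=e_rD_r$. Take $w\geq\max a_r$ with $\varepsilon w\geq\mu(D_1)$.

Suppose that $(\mathfrak a_x\cdot C)>\varepsilon w\deg C$. We show by descending induction that $C$ lies on an integral variety $Z_r\subset X$ of dimension $r$ and degree at most $D_r$. For $r=1$ this contradicts Lemma \ref{contact}, because $(\mathfrak a_x\cdot C)\leq(Y\cdot C)_x$.

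Given $Z_r$ with $r\geq2$, take a finite linear projection $\pi:Z_r\to\pp^r$. Let $f\neq0$ be the norm of $t$. The characteristic polynomial of $t$ shows that $t$ divides $\pi^*f$. On a general line $\ell$ through $\pi(x)$, the form $f$ is the product of the norms of $t$ on the curves in $\pi^{-1}(\ell)$. These have total degree at most $D_r$, so $\mult_{\pi(x)}f\leq D_r\,\mu(D_r)$ by Lemma \ref{contact}. The colength of $(f)+\m_{\pi(x)}^{a_r}$ is therefore at most the right side of \eqref{count}, and this ideal contains a non-zero form of degree $e_r$. Its pull-back $g$ to $Z_r$ lies in $\I_Y+\m_x^{a_r}$. Comparing orders on each branch of $C$, we find
$$\bigl((\I_Y+\m_x^{a_r})\cdot C\bigr)\geq\frac{a_r}{w}(\mathfrak a_x\cdot C)>e_r\deg C.$$
So $g$ vanishes on $C$, and we let $Z_{r-1}$ be a component of $\{g=0\}$ containing $C$.

For $C\subset Y$ one has $(\mathfrak a_x\cdot C)=w\mult_xC$, which gives the last assertion.
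\end{proof}

\begin{definition}
An effective $(s-1)$-cycle $\gamma$ on $X$ is \emph{$(D,\beta)$-sparse} if, for a general linear space $\Pi\subset\pp^N$ of codimension $s-1$, no integral curve of degree at most $D$ in $\pp^N$ contains more than $\beta$ points of the finite set $|\gamma|\cap\Pi$.
\end{definition}

\begin{lemma}\label{sparse}
For every $\tau>0$ there are $D$ and $\eta>0$ with the following property. If $\gamma$ is a $(D,\eta k)$-sparse effective $(s-1)$-cycle on $Y$ of degree at most $\tau k$, then
$$H^s\bigl(X,\I_{Y\langle\gamma\rangle}\otimes B(l)\bigr)=0\quad\text{for all } l\geq k/2.$$
\end{lemma}

\begin{proof}
Cut with $s-1$ general hyperplanes. We obtain a smooth variety $X_0$ and a finite scheme $\Gamma_0\subset X_0$ with ideal $\bigcap_x(\I_Y+\m_x^{m_x})$, where $\sum m_x\leq\tau k$. By the restriction sequences and Serre vanishing, it suffices to prove that $H^1(X_0,\I_{\Gamma_0}\otimes B(l))=0$ for all $l\geq k/2$.

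It is enough to find an ideal $\mathfrak b\subset\I_{\Gamma_0}$ on $X_0$ with finite cosupport and $\sigma(\mathfrak b)\leq k/3n$. Indeed, on a log resolution of $\mathfrak b$ the class $\sigma(\mathfrak b)A$ minus the divisor of $\mathfrak b$ is nef. Since $\omega_{X_0}=\omega_X(s-1)_{|X_0}$, Nadel vanishing gives $H^1(X_0,\mathcal J(\mathfrak b^n)\otimes B(l))=0$ for $l\geq k/2$ and $k\gg0$. By Skoda's theorem $\mathcal J(\mathfrak b^n)\subset\mathfrak b\subset\I_{\Gamma_0}$, and the quotient has finite length. See \cite[Sections 9.4 and 9.6]{La2} for these two theorems.

Apply Lemma \ref{seshadri} with $\varepsilon=1/(12n\tau)$. Let $\Sigma$ be the set of points with $0<m_x<w$, and put
$$\mathfrak b:=\I_\Sigma^{\,w}\cdot\prod_{m_x\geq w}\mathfrak a_x^{\lceil m_x/w\rceil}.$$
The second factor has $\sigma\leq\sum2\varepsilon m_x\leq k/6n$.

To estimate $\sigma(\I_\Sigma)$, fix $e\geq 1$. As long as possible, remove from $\Sigma$ a set of $\binom{e+2}{2}$ points that impose independent conditions on forms of degree $e$. The ideal of each such set is $(e+1)$-regular, so together they contribute at most $2\tau k/(e+2)$. The remaining points impose fewer than $\binom{e+2}{2}$ conditions. The common zero locus of the forms of degree $e$ through them therefore contains no surface. By B\'ezout's theorem it has at most $D:=e^N$ components, each of degree at most $D$. So at most $D\eta k$ points remain once $\eta k\geq1$, and
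$$\sigma(\I_\Sigma^{\,w})\leq w\Bigl(\frac{2\tau}{e+2}+D\eta\Bigr)k.$$
Choosing $e$ large and then $\eta$ small makes this at most $k/6n$.
\end{proof}

The part of a cycle that is not sparse lies on a variety of bounded degree. The proof uses the infinitesimal argument of Gruson and Peskine \cite{GP} for Laudal's trisecant lemma.

\begin{lemma}\label{lifting}
Given $\tau,D,\eta$, there is $D'$ with the following property for $k\gg0$. For every effective $(s-1)$-cycle $\gamma$ on $X$ of degree at most $\tau k$, there is a reduced $s$-cycle $Z$ on $X$, possibly zero, of degree at most $D'$, such that the components of $\gamma$ not contained in $Z$ form a $(D,2\eta k)$-sparse cycle.
\end{lemma}

\begin{proof}
Let $\Pi$ be the geometric generic linear space of codimension $s-1$. Call an integral curve of degree at most $D$ \emph{rich} if it contains more than $\eta k$ points of $|\gamma|\cap\Pi$. For $k\gg0$ rich curves lie in $\Pi$. Two of them share at most $D^2$ points, so there are at most $R:=\lceil2\tau/\eta\rceil$ of them. Their union $C_\Pi$ is defined over the function field of the Grassmannian. The points cut out by $\Pi$ on a component of $\gamma$ are conjugate over this field, so $C_\Pi$ contains all of them or none. Let $\Sigma$ be the union of the components of the first kind. The other components form a $(D,\eta k)$-sparse cycle, and we may assume $\Sigma\neq\emptyset$.

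Let $Z'\subset X$ be the common zero locus of the forms of degree $D'':=\max(RD,\deg X)$ vanishing on $\Sigma$. We claim that $\dim Z'\leq s$. Granting this, let $Z$ be the sum of the $s$-dimensional components of $Z'$. A component of $\Sigma$ not contained in $Z$ is a component of $Z'$. The components of $Z'$ have total degree at most $D':=(D'')^N$, and $D'\leq\eta k$ for $k\gg0$. The lemma follows.

For $s=1$ the claim is clear, since $\Sigma\subset C_\Pi$. For $s\geq2$ it suffices to show that a general projection $\overline\Sigma\subset\pp^{s+1}$ of $\Sigma$ lies on a hypersurface of degree at most $RD$, since a variety of dimension greater than $s$ would project dominantly. The preimage of a general plane of $\pp^{s+1}$ is a general space $\Pi$, in which the centre of projection is general. So a general plane section of $\overline\Sigma$ lies on a reduced curve of degree $g\leq RD$, which varies algebraically with the plane. Each component of this curve contains more than $\eta k>g(g+1)$ points of $\overline\Sigma$.

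Take coordinates $(u,z)\in\mathbb C^3\times\mathbb C^{s-1}$. Write the plane as $z=\alpha u$, for a matrix $\alpha$, and the curve as $f(\alpha,u)=0$. If $(u,z)$ lies on the cone over $\overline\Sigma$, then $f(\alpha,u)=0$ for all $\alpha$ in the domain of $f$ with $\alpha u=z$. Differentiating, the forms
$$u_a\frac{\partial f}{\partial\alpha_{lb}}-u_b\frac{\partial f}{\partial\alpha_{la}}$$
vanish on the plane section of $\overline\Sigma$. They have degree $g+1$ in $u$, so they vanish on the whole curve. Hence the hypersurface $\{f=0\}$ is tangent to the fibres of $(\alpha,u)\mapsto(u,\alpha u)$. It is therefore, generically, the preimage of a hypersurface of $\pp^{s+1}$. The general plane section of this hypersurface is our curve. So it has degree $g$ and contains $\overline\Sigma$.
\end{proof}

For an effective $(s-1)$-cycle $\gamma$ on $Y$ and $\Gamma:=Y\langle\gamma\rangle$, we let
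$$\Lambda_\gamma\subset H^{s-1}(\Gamma,B(k))^{\vee}=H^0\bigl(\omega_\Gamma\otimes B^{\vee}(-k)\bigr)$$
be the annihilator of the image of $H^{s-1}(X,B(k))$. For $s\geq2$ this is the whole space.

\begin{prop}\label{structure}
For every $\tau>0$ there is a constant $\kappa$ such that $\dim\Lambda_\gamma\leq\kappa$ whenever $\deg\gamma\leq\tau k$, and every non-zero $\theta\in\Lambda_\gamma$ then satisfies
$$\deg\Supp(\theta)\geq\begin{cases}k\,\delta_1(X,B)-\kappa,&\text{if } s=1,\\ k\,\delta_s(X,B),&\text{if } s\geq2.\end{cases}$$
\end{prop}

\begin{proof}
Take $D,\eta$ from Lemma \ref{sparse}, and take $Z$ from Lemma \ref{lifting} applied with $\eta/4$. Fix an integer $\nu\geq2\tau/\eta$. Let $\gamma'$ be the part of $\gamma$ formed by the components which are not contained in $Z$ or have multiplicity greater than $\nu$. The components of the second type have reduced degree at most $\eta k/2$ in total, so $\gamma'$ is $(D,\eta k)$-sparse.

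Set $T:=X\langle\nu Z\rangle$. These schemes lie in a bounded family independent of $k$. Indeed the cycles $Z$ do, and the formation of $T$ commutes with specialization over a dense open subset of any reduced parameter space, so one concludes by Noetherian induction. In particular $\I_T(e)$ is globally generated for a fixed $e$, and $H^s(X,\I_T\otimes B(k))=0$ for $k\gg0$.

We claim that $\I_T$ kills $\Lambda_\gamma$. Let $f\in H^0(\I_T(e))$ and $\theta\in\Lambda_\gamma$. By the Zariski--Nagata theorem, $f$ vanishes to order at least $\nu$ along every subvariety of $Z$. So $f\theta$ vanishes at the generic point of each component of $\gamma-\gamma'$. Hence $f\theta$ is a functional on $H^{s-1}(Y\langle\gamma'\rangle,B(k-e))$ that annihilates the image of $H^{s-1}(X,B(k-e))$. It is zero by Lemma \ref{sparse}, which proves the claim.

By Lemma \ref{contact}, $Y$ contains no component of $T$, so we have an exact sequence
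$$H^{s-1}(T,B(k))\longrightarrow H^{s-1}(T\cap Y,B(k))\stackrel{\partial}{\longrightarrow}H^s(T,B).$$
By the claim, $\Lambda_\gamma$ is a space of functionals on the middle term. They vanish on the first term, which is a quotient of $H^{s-1}(X,B(k))$. Therefore $\dim\Lambda_\gamma\leq h^s(T,B)$, which is bounded. Moreover every non-zero $\theta\in\Lambda_\gamma$ has the form $\Theta\circ\partial$ for a non-zero $\Theta\in H^0(\omega_T\otimes B^{\vee})$. In other words, $\theta$ is the image of $\Theta$ under the adjunction map
$$\omega_T\otimes\O_Y\hookrightarrow\omega_{T\cap Y}(-k),$$
which is injective by the long exact sequence of $\mathcal Ext$ sheaves.

Let $T':=\Supp(\Theta)$. Then $\deg T'\geq\delta_s(X,B)$, and there is an exact sequence
$$0\longrightarrow\O_{T'}\stackrel{\Theta}{\longrightarrow}\omega_T\otimes B^{\vee}\longrightarrow\mathcal Q\longrightarrow0.$$
Restricting to $Y$ shows that $\O_{\Supp(\theta)}$ is the quotient of $\O_{T'\cap Y}$ by the image of $\mathcal Tor_1(\mathcal Q,\O_Y)$. The pairs $(T,\Theta)$, and hence the sheaves $\mathcal Q$, lie in a bounded family. So the associated subvarieties of $\mathcal Q$ have bounded degree, and its largest subsheaf with finite support has bounded length. By Lemma \ref{contact}, $Y$ contains no associated subvariety of positive dimension. Thus $\mathcal Tor_1(\mathcal Q,\O_Y)$ has finite, bounded length. Since $\deg(T'\cap Y)=k\deg T'$, we are done.
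\end{proof}

\begin{proof}[Proof of Theorem \ref{lefschetz}]
Write $\delta=\delta_s(X,B)$ and let $T$ be a subscheme attaining this minimum. For $k\gg0$ and general $Y$, the map $H^{s-1}(T\cap Y,B(k))\to H^s(T,B)$ is onto. So $\delta_{s-1}(Y,B(k))\leq k\delta$.

Conversely, let $\Gamma'\subset Y$ have dimension $s-1$ and degree at most $k\delta$, with $H^{s-1}(\Gamma',B(k))\neq0$. We may assume that $\Gamma'$ is pure. Then $\Gamma'\subset Y\langle\gamma\rangle$ for $\gamma=[\Gamma']$. A non-zero section of $\omega_{\Gamma'}\otimes B^{\vee}(-k)$ is an element of $\Lambda_\gamma$ with support in $\Gamma'$. Hence $\deg\Gamma'\geq k\delta$, by Proposition \ref{structure} with $\tau=\delta$.
\end{proof}

\section{Lazarsfeld--Mukai bundles and asymptotic vanishing}

We now carry out the inductive step described in the introduction.

\begin{prop}\label{step}
Let $Y\subset X$ be a smooth divisor. Let $L$ and $L':=L(-Y)$ be globally generated, with $H^1(X,L')=0$. Fix integers $j,a\geq0$ and assume the following.
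\begin{enumerate}
\item[(i)] $H^s\bigl(Y,Q_u(L_{|Y})\otimes\bw^{j-u}M_{L'}\otimes B'\bigr)=0$ for all $u\leq j$ and for $B'=B,\ B(Y)$.
\item[(ii)] $H^s\bigl(X,Q_v(L')\otimes B(Y)\bigr)=0$ for $v\leq j$.
\item[(iii)] $H^s\bigl(X,Q_v(L')\otimes B\bigr)=0$ for $v<j-a$.
\item[(iv)] For $u\leq a$, the map
$$\bw^uH^0(Y,L)\otimes H^{s-1}(X,B(Y))\longrightarrow H^{s-1}\bigl(Y,Q_u(L_{|Y})\otimes B(Y)\bigr)$$
is surjective.
\end{enumerate}
Then $H^s(X,Q_j(L)\otimes B)=0$.
\end{prop}

\begin{proof}
Write $V=H^0(X,L)$, $W=H^0(X,L')\subset V$ and $\overline V=V/W=H^0(Y,L)$, and put $Q=Q_j(L)$. The Lazarsfeld--Mukai bundle $F=\ker(\overline V\otimes\O_X\to L_{|Y})$ sits in an exact sequence of vector bundles
$$0\longrightarrow M_{L'}\longrightarrow M_L\longrightarrow F\longrightarrow0.$$
Near a point of $Y$ there is a frame $e_0,e_1,\ldots$ of $\overline V\otimes\O_X$ such that $te_0,e_1,\ldots$ is a frame of $F$, where $t$ is an equation of $Y$. It follows that
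$$\bigl(\bw^u\overline V\otimes\O_X\bigr)/\bw^uF\cong Q_u(L_{|Y}).$$

Filter $\bw^jV$ by the images of $\bw^uV\otimes\bw^{j-u}W$, and filter $\bw^jM_L$ by the images of $\bw^uM_L\otimes\bw^{j-u}M_{L'}$. The maps $\bw^uF\otimes\bw^{j-u}M_{L'}\to\bw^u\overline V\otimes\bw^{j-u}W\otimes\O_X$ on graded pieces are injective. We thus obtain a filtration $\Phi_0\subset\cdots\subset\Phi_j=Q$ and exact sequences
$$0\to Q_u(L_{|Y})\otimes\bw^{j-u}M_{L'}\to\Phi_u/\Phi_{u-1}\to\bw^u\overline V\otimes Q_{j-u}(L')\to0.$$
Let $\Phi:=\Phi_{\min(a,j)}$. By (i) and (iii) we have $H^s((Q/\Phi)\otimes B)=0$, so the map
$$\iota:H^s(\Phi\otimes B)\longrightarrow H^s(Q\otimes B)$$
is surjective. We show that it is zero.

By (i) and (ii), $H^s(\Phi\otimes B(Y))=0$. Since $\Phi$ is torsion-free, every class in $H^s(\Phi\otimes B)$ is the coboundary of a class in $H^{s-1}(\Phi_{|Y}\otimes B(Y))$. Choose a splitting $V=\overline V\oplus W$. Then $M_{L}\otimes\O_Y=M_{L_{|Y}}\oplus(W\otimes\O_Y)$, whence
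$$Q_{|Y}=\bigoplus_uQ_u(L_{|Y})\otimes\bw^{j-u}W.$$
The sheaf $\Phi$ is generated by $\bigoplus_{u\leq a}\bw^u\overline V\otimes\bw^{j-u}W$, so $\Phi_{|Y}$ maps into the summands with $u\leq a$. By (iv), after twisting by $B(Y)$, every class of degree $s-1$ in these summands is the restriction of a class in $H^{s-1}(X,Q\otimes B(Y))$. Its coboundary in $H^s(Q\otimes B)$ is therefore zero. Hence $\iota=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\delta=\delta_s(X,B)$. By Proposition \ref{nonvan} and \eqref{koszul}, it remains to prove that for every $0<\tau_0<\delta$
\begin{equation}\label{goal}
H^s\bigl(X,Q_j(L_d)\otimes B\bigr)=0\quad\text{for } j\leq\tau_0\,d^s/s!\ \text{ and }\ d\gg0.
\end{equation}
We argue by induction on $s$, for all $X,A,P,B$ at once.

Fix a rational number $\tau$ with $\tau_0<\tau<\delta$, and then $0<\varepsilon\leq1$ with $4n\varepsilon(5n)^{s-1}\tau\leq1$. Next fix a large $k$ with $\tau k\in\mathbb Z$ and a general $Y\in|A^k|$, so that Lemma \ref{seshadri} holds for $\varepsilon$, Proposition \ref{structure} holds for $\tau$, and, if $s\geq2$, Theorem \ref{lefschetz} holds. Set
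$$a(d):=\Bigl\lfloor\frac{\tau k\,d^{s-1}}{(s-1)!}\Bigr\rfloor.$$
We verify (i), (ii) and (iv) of Proposition \ref{step} for $L=L_d$, $a=a(d)$ and every $j\leq\tau d^s$, when $d$ is at least some $d_0\geq k$.

For (i), recall that $Q_u(L_{|Y})=\bw^{u-1}M_{L_{|Y}}\otimes L_{|Y}$, and note that $M_{L'}\otimes\O_Y$ is the sum of $M_{L'_{|Y}}$ and a trivial bundle. Exterior powers are summands of tensor powers. We apply Proposition \ref{crude} on $Y$ with $i=s$, $G=L\otimes B'$, $e=\lfloor d/2\rfloor$ and $b=d/2$. For $d\gg0$ it allows at least $d^s/(4n\varepsilon(5n)^{s-1})\geq\tau d^s$ factors.

For (ii), we have $H^s(X,B(k))=0$, so the group in question embeds in $H^{s+1}(X,\bw^vM_{L'}\otimes B(k))$. We apply Proposition \ref{crude} on $X$, where the hypothesis on multiplicities holds with constant $1$. Take $i=s+1$, $G=B(k)$, $e=\lfloor d/2\rfloor$ and $b=k/2$. For $d\gg0$ it allows at least $kd^s/(4n(5n)^s)$ factors. This exceeds $\tau d^s$ because $k$ is large.

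For (iv), suppose first that $s\geq2$. Then $\tau k<\delta_{s-1}(Y,B(k))$ by Theorem \ref{lefschetz}, and the target of the map vanishes by \eqref{goal} for $s-1$ on $Y$. If $s=1$, then $a(d)=\tau k$. For $k$ large we have $k\delta-\kappa\geq\tau k+\kappa$. Proposition \ref{structure} then gives the hypothesis of Lemma \ref{weightone} in each degree $1\leq u\leq\tau k$, with $G=B(k)_{|Y}$ and $U$ the image of $H^0(X,B(k))$.

Now define $J(d):=0$ for $d<d_0$ and $J(d):=J(d-k)+a(d)$ for $d\geq d_0$. Then $J(d)\leq\tau d^s$ and $J(d)=\tau d^s/s!+O(d^{s-1})$. We claim that $H^s(X,Q_j(L_d)\otimes B)=0$ for $d\geq d_0$ and $j\leq J(d)$. This follows from Proposition \ref{step} by induction on $d$. Indeed $j-a(d)\leq J(d-k)$, so condition (iii) is the claim for $d-k$ if $d-k\geq d_0$, and is empty otherwise. Since $\tau>\tau_0$, we obtain \eqref{goal}.
\end{proof}

\subsection{Computing the constant}
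It remains to evaluate $\delta_s$ in the two situations considered in the introduction.

\begin{proof}[Proof of Theorem \ref{universal}]
Let $T\subset X\subset\pp^N$ have pure dimension $s$ and degree at most $b+s+1$. A general linear section of codimension $s$ is a finite scheme of length $\deg T$. It imposes independent conditions on forms of every degree at least $b+s$. The restriction sequences then give $H^{s+1}(\pp^N,\I_T(b))=0$, and so $H^s(T,\O_T(b))=0$. Thus $\delta_s(X,A^b)\geq b+s+2=b+q+1$. A hypersurface $T$ of degree $b+q+1$ in a linear $\pp^q\subset X$ has $\omega_T=\O_T(b)$, so it attains the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
Let $Z\subset X$ be a subvariety of dimension $s$. Some invariant $s$-form is non-zero on a resolution of $Z$, and its trace is a non-zero section of $\omega_Z$. Hence $H^s(Z,\O_Z)\neq0$, and $\delta_s(X,\O_X)$ is the least degree of such a subvariety. In the principally polarized case, the class $\theta^{n-s}/(n-s)!$ is integral and primitive, of degree $n!/(n-s)!$. By assumption the class of every effective $s$-cycle is an integer multiple of it. So $\delta_s(X,\O_X)/s!=m_q\binom ns$.
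\end{proof}

\begin{remark}
Our argument gives only the leading term of $c_q(d)$. One may ask whether the best bound provided by Proposition \ref{nonvan} is exact for $d\gg0$ up to a bounded error. On projective space, a hypersurface of degree $b+q+1$ in a linear $\pp^q$ gives precisely the value conjectured in \cite{EL2}. We do not prove that exact statement here.
\end{remark}

\end{document}
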